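\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\def\pa{\partial}
\def\e{\epsilon}
\def\V{\mathcal{V}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}
\title{\Large\bf Sharp scalar curvature plus mean curvature inequalities in three-manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Perelman's volume comparison theorem to compact three-manifolds whose boundary is not minimal. First, we prove a sharp topological lower bound for the negative parts of the scalar curvature and the boundary mean curvature. It shows that the suprema, over all conformal classes, of Escobar's scalar-flat invariant and of the mixed invariants of Chen, Ho and Sun are negative whenever the double has positive simplicial volume. For hyperbolic manifolds it gives the exact suprema of the mixed invariants in an explicit range of parameters. Second, we prove that a hyperbolic metric with strictly convex boundary uniquely minimizes volume minus total mean curvature among mean convex metrics with scalar curvature at least $-6$ and the same boundary metric. This is a Shi--Tam type inequality for boundaries of arbitrary genus. Third, we prove the positivity and rigidity of the volume-renormalized mass relative to every convex cocompact hyperbolic three-manifold.

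\medskip
{\bf 2020 MSC:} Primary 53C21, 53C18; Secondary 53C24, 57K32, 35J60.
\end{abstract}

\section{Introduction}

By the solution of the Yamabe problem, every conformal class on a closed manifold contains a metric which minimizes the normalized total scalar curvature. The larger aim of the theory is to maximize this minimum over all conformal classes, and to recognize Einstein metrics as the maximizers. In dimension three the negative case was settled by Perelman \cite{Pe}. A metric with scalar curvature $R\geq-6$ on a closed oriented three-manifold $N$ has volume at least $v_3\|N\|$, where $\|N\|$ is the simplicial volume and $v_3=1.0149\ldots$ is the volume of a regular ideal tetrahedron. Hyperbolic metrics give equality. By doubling, Agol, Storm and Thurston \cite{AST} treated manifolds with minimal boundary.

For manifolds with boundary there is a whole family of Yamabe problems, in which both the scalar curvature and the mean curvature are prescribed. It was introduced by Escobar \cite{E1,E2,E3} and studied by Han and Li \cite{HL} and Ara\'ujo \cite{Ar}, among others. Chen, Ho and Sun \cite{CHS} showed that a conformal class with negative Yamabe constant contains exactly one metric with any prescribed pair of negative curvatures, and they studied a two-parameter family of conformal invariants attached to this problem. In this paper we let the conformal class vary.

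We first fix some notation. Three-manifolds are smooth, connected and oriented. The second fundamental form $A_g$ of the boundary is taken with respect to the outward normal, and $h_g=\frac12\tr A_g$, so that the Euclidean unit ball has $h=1$. We write $x^-=\max\{-x,0\}$. For a compact three-manifold $M$ with nonempty boundary, let
$$E[u]=\int_M(8|\nabla u|^2+R_gu^2)\,d\mu_g+4\int_{\pa M}h_gu^2\,d\sigma_g .$$
For $a,b\geq0$, not both zero, define
$$Y_{a,b}(M,[g])=\inf_{u>0}\frac{E[u]}{a\|u\|_{L^6(M)}^2+4b\|u\|_{L^4(\pa M)}^2},\qquad \sigma_{a,b}(M)=\sup_{[g]}Y_{a,b}(M,[g]).$$
The numbers $Y_{a,b}$ are the invariants of \cite{CHS} with constant weights. The endpoints $Y=Y_{1,0}$ and $Q=Y_{0,1/4}$ are Escobar's invariants for minimal boundary and for scalar-flat metrics. We put $\sigma_Q=\sigma_{0,1/4}$. Finally, let $DM$ be the double of $M$ and set
$$V(M)=\tfrac12v_3\|DM\|,\qquad \chi_-(\pa M)=\sum_\Sigma\chi(\Sigma)^-,$$
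where $\Sigma$ runs over the components of $\pa M$. If $M$ is hyperbolic with totally geodesic boundary, or if its interior has a complete hyperbolic metric of finite volume, then $V(M)$ is the hyperbolic volume.

\begin{theorem}\label{thm:concave}
Let $M$ be a compact three-manifold with nonempty boundary. For every Riemannian metric $g$ on $M$ and every $t>0$,
\begin{equation}\label{eq:main}
\int_M\Big(\frac{R_g^-}{6}\Big)^{\frac32}d\mu_g+\frac1{2\tanh t}\int_{\pa M}(h_g^-)^2\,d\sigma_g\ \geq\ V(M)-\pi\chi_-(\pa M)\,t .
\end{equation}
If $V(M)>0$, equality holds if and only if a constant multiple of $g$ is hyperbolic with all principal curvatures of $\pa M$ equal to $-\tanh t$.
\end{theorem}

The extremal metrics are obtained from hyperbolic manifolds with totally geodesic boundary by removing an embedded collar of width $t$. If $R_g\geq-6$ and $h_g\geq-\tanh t$, then \eqref{eq:main} gives
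$$\Vol(M,g)+\tfrac12\tanh t\,\Area(\pa M,g)\geq V(M)-\pi\chi_-(\pa M)\,t .$$
The limit $t=0$ is the inequality of \cite{AST}.

The proof is given in Section \ref{S3}. Doubling along a concave boundary creates negative scalar curvature, and a general boundary metric does not fit any hyperbolic collar. However, its conformal class always does. We insert a Fuchsian collar between two copies of $M$, matching only the conformal classes, and compute the exact cost of the collar by a sum of squares. Gluing inequalities for Yamabe constants go back to Kobayashi \cite{Ko} and, along minimal boundaries, to Akutagawa and Botvinnik \cite{AB}. On the extremal metrics, the left side of \eqref{eq:main} is the $W$-volume of Krasnov and Schlenker \cite{KS}.

A lower bound for $|Y|$ does not by itself give one for $|Q|$. For example, on the product of a hyperbolic surface with an interval of length $\e$, the number $|Y|^{3/2}$ has order $\e$ while $Q^2$ has order $\e^2$. To our knowledge, no manifold of dimension at least three was known to have $\sigma_{a,b}<0$ for some $b>0$. In Section \ref{S7} we prove the following.

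\begin{theorem}\label{thm:inv}
Let $M$ be a compact three-manifold with nonempty boundary.
\begin{enumerate}
\item[(i)] If $V(M)>0$, then $\sigma_{a,b}(M)<0$ for all $a,b\geq0$ not both zero, and
$$\sigma_Q(M)^2\geq32\sup_{t>0}\ \tanh t\,\big(V(M)-\pi\chi_-(\pa M)t\big).$$
\item[(ii)] Let $g_*$ be a hyperbolic metric on $M$ with all principal curvatures of $\pa M$ equal to $-\theta$, where $0<\theta\leq1$. Put $a=6\Vol(M,g_*)^{2/3}$ and $b=\theta\Area(\pa M,g_*)^{1/2}$. Then
$$\sigma_{a,b}(M)=Y_{a,b}(M,[g_*])=-1 .$$
\item[(iii)] If $M$ has an ideal triangulation with $\ell$ tetrahedra, then $\sigma_Q(M)\geq-8\sqrt{\omega\ell}$, where $\omega=3\arccos\frac13-\pi$.
\end{enumerate}
\end{theorem}

Since $\sigma_{ca,cb}=\sigma_{a,b}/c$, part (ii) computes $\sigma_{a,b}$ for every compact hyperbolic manifold with geodesic boundary and for every cusped hyperbolic manifold, as long as $b/a$ lies below a threshold given by the maximal embedded collar or cusp. Beyond this threshold we obtain only bounds. For the exterior of the figure-eight knot, (i) and (iii) give $-8.41<\sigma_Q<-8.05$.

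We next turn to convex boundaries, and compare metrics which agree on $\pa M$.

\begin{theorem}\label{thm:convex}
Let $(M,g_0)$ be a compact hyperbolic three-manifold with nonempty strictly convex boundary. Let $g$ be a metric on $M$ with $R_g\geq-6$ and $h_g>0$ which induces the same metric on $\pa M$ as $g_0$. Then
\begin{equation}\label{eq:ST}
\Vol(M,g)-\int_{\pa M}h_g\,d\sigma\ \geq\ \Vol(M,g_0)-\int_{\pa M}h_{g_0}\,d\sigma .
\end{equation}
Equality holds if and only if $g$ is the pull-back of $g_0$ by a diffeomorphism which fixes $\pa M$ pointwise.
\end{theorem}

In particular, $h_g\geq h_{g_0}$ forces $\Vol(M,g)\geq\Vol(M,g_0)$. The comparison metric is widely available. Suppose that the interior of $M$ admits a convex cocompact hyperbolic metric and that all boundary components have genus at least two. Then every metric on $\pa M$ with Gauss curvature greater than $-1$ is induced by a unique such $g_0$, by Labourie \cite{La} and Schlenker \cite{Sc}. Thus Theorem \ref{thm:convex} is a counterpart, for arbitrary genus, of the theorem of Shi and Tam \cite{ST1}. The hyperbolic versions in \cite{WY,ST2} compare with convex spheres in $\mathbb H^3$. The variational theory of the volume with fixed boundary metric and constant scalar curvature was developed by Miao and Tam \cite{MT}.

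A manifold $(M,g_0)$ as above extends to a complete convex cocompact hyperbolic manifold $(X,g_0)$ of infinite volume, and every such $X$ arises in this way. Let $r$ be the distance to $M$, and let $M_\rho=\{r\leq\rho\}$. Consider a metric $g=g_0+k$ on $X$ with
\begin{equation}\label{eq:decay}
|k|+|\nabla k|+|\nabla^2k|\leq Ce^{-\delta r}\quad\text{for some }\delta>1,
\end{equation}
where norms and derivatives refer to $g_0$. Its volume-renormalized mass, introduced by Dahl, Kr\"oncke and McCormick \cite{DKM}, is $m(g)=\lim_{\rho\to\infty}m_\rho(g)$, where
$$m_\rho(g)=\int_{\pa M_\rho}(\dv k-d\tr k)(\nu)\,d\sigma_{g_0}+4\big(\Vol(M_\rho,g)-\Vol(M_\rho,g_0)\big).$$

\begin{theorem}\label{thm:mass}
Let $(X,g_0)$ be a convex cocompact hyperbolic three-manifold of infinite volume. If $g$ satisfies \eqref{eq:decay} and $R_g\geq-6$, then $m(g)$ exists in $[0,\infty]$. If $m(g)=0$, then $(X,g)$ is isometric to $(X,g_0)$.
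\end{theorem}

For $X=\mathbb H^3$ this was proved in \cite{DKM}. See also Brendle and Chodosh \cite{BC} and Kr\"oncke, Oronzio and Pinoy \cite{KOP} for results with spherical conformal infinity. For general $X$, the earlier results known to us concern metrics which are close to $g_0$ or conformal to it \cite{HJS,DKM}. When $\delta>2$ the boundary integral tends to zero, and Theorem \ref{thm:mass} says that $g_0$ minimizes the renormalized volume.

The proofs of Theorems \ref{thm:convex} and \ref{thm:mass} occupy Sections \ref{S4}--\ref{S6}. Using theorems of Brooks \cite{Br} and Agol \cite{Ag}, we transplant a compactly supported deformation of $g_0$ into a closed hyperbolic manifold, where Perelman's theorem applies. This step is in the spirit of Lohkamp's reduction of the positive mass theorem to the torus \cite{Lo}. Related approximations of hyperbolic manifolds appear in \cite{PS}. Theorem \ref{thm:mass} then follows by a cut-off argument. For Theorem \ref{thm:convex} we extend $g$ by the parabolic method of Bartnik \cite{Ba} and Shi and Tam \cite{ST1}, along which the difference of the two sides of \eqref{eq:ST} is non-increasing.

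\section{Conformal invariants and some elementary estimates}\label{S2}

For $\theta\in\mathbb R$ and $u\in H^1(M)$, let
$$J_\theta[u]=E[u]+2\int_Mu^6\,d\mu_g+2\theta\int_{\pa M}u^4\,d\sigma_g .$$
Replacing $g$ by $w^4g$ replaces $J_\theta[u]$ by $J_\theta[wu]$. For $\theta>0$ we may therefore define
$$\V_\theta(M,[g])=-\frac14\inf_uJ_\theta[u],\qquad F_\theta(g)=\int_M\Big(\frac{R_g^-}6\Big)^{\frac32}d\mu_g+\frac1{2\theta}\int_{\pa M}(h_g^-)^2\,d\sigma_g .$$
Note that $F_\theta$ is scale invariant. On a closed manifold we omit $\theta$ and all boundary terms.

\begin{lemma}\label{lem:VF}
We have $0\leq\V_\theta(M,[g])\leq F_\theta(g)$. If $R_g=-6$ and $h_g=-\theta$, then $u=1$ minimizes $J_\theta$ and $\V_\theta=F_\theta(g)$. Conversely, if $\V_\theta=F_\theta(g)>0$, then a constant multiple of $g$ has $R=-6$ and $h=-\theta$. The first two assertions also hold on closed manifolds.
\end{lemma}

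\begin{proof}
Taking $u=0$ gives $\V_\theta\geq0$. The upper bound follows from
\begin{equation}\label{eq:young}
Rx+2x^3\geq-4\Big(\frac{R^-}6\Big)^{\frac32},\qquad 4hx+2\theta x^2\geq-\frac{2(h^-)^2}{\theta}\qquad(x\geq0),
\end{equation}
applied with $x=u^2$. Both are equalities when $x=1$, $R=-6$ and $h=-\theta$. This proves the second assertion.

If $\V_\theta>0$, then $E$ takes negative values, so $Y(M,[g])<0$. By \cite[Theorem 1.1]{CHS}, there is a smooth $w>0$ such that $w^4g$ has $R=-6$ and $h=-\theta$. By the second assertion, $J_\theta[w]=-4\V_\theta$. On the other hand, \eqref{eq:young} gives $J_\theta[w]\geq8\int_M|\nabla w|^2\,d\mu_g-4F_\theta(g)$. Hence $w$ is constant if $\V_\theta=F_\theta(g)$.
\end{proof}

\begin{lemma}\label{lem:var}
Suppose that $R_g=-6$, and let $g(s)$ be a smooth path of metrics with $g(0)=g$ and $g'(0)=k$. Then
\begin{align*}
&\frac d{ds}\Big|_{s=0}\Big[\int_M\Big(\frac{R^-}6\Big)^{\frac32}d\mu-\int_{\pa M}h\,d\sigma\Big]\\
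&\qquad=\frac14\int_M\langle\Ric_g+2g,k\rangle\,d\mu_g+\frac14\int_{\pa M}\langle A_g-2h_gg|_{\pa M},k|_{\pa M}\rangle\,d\sigma_g .
\end{align*}
\end{lemma}

\begin{proof}
The function $(R^-/6)^{3/2}$ agrees with $-\frac14(R+2)$ to first order at $R=-6$. The claim now follows from the standard formula (see \cite{Ar}) that the first variation of $\int_MR\,d\mu+4\int_{\pa M}h\,d\sigma$ is
\[-\int_M\langle\Ric-\tfrac12Rg,k\rangle\,d\mu-\int_{\pa M}\langle A-2hg|_{\pa M},k|_{\pa M}\rangle\,d\sigma.\qedhere\]
\end{proof}

Let $S$ be a closed two-sided surface, not necessarily connected, in the interior of a three-manifold. A \emph{metric with corners} along $S$ consists of smooth metrics on the pieces obtained by cutting along $S$ which induce the same metric on $S$ from both sides. Its \emph{jump} $j:S\to\mathbb R$ is the sum of the mean curvatures of the two sides, each taken with respect to its own outward normal. On a closed manifold we define
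$$E[u]=\int(8|\nabla u|^2+Ru^2)\,d\mu+4\int_Sju^2\,d\sigma .$$
This is the sum of the energies of the pieces. We then define $J$ and $\V$ as before.

We use a smoothing of the kind introduced by Miao \cite{Mi}. After changing the pieces by diffeomorphisms supported near $S$, we may write $g=dr^2+\gamma_r$ near $S$. Here $\gamma_r$ is continuous in $r$, and smooth for $r\leq0$ and for $r\geq0$. Let $\phi_\e\geq0$ be a standard mollifier in $r$, and let $\eta(r)$ be a fixed cut-off function equal to $1$ near $0$. Replace $\gamma$ by $\gamma+\eta(\phi_\e*\gamma-\gamma)$, and call the resulting smooth metric $g_\e$.

\begin{lemma}\label{lem:smooth}
As $\e\to0$, the metrics $g_\e$ converge uniformly to $g$, and
$$R_{g_\e}=4j\phi_\e(r)+b_\e,$$
where $b_\e$ is uniformly bounded and converges to $R_g$ pointwise off $S$.
\end{lemma}

\begin{proof}
The scalar curvature of $dr^2+\gamma_r$ is
\begin{equation}\label{eq:Rfol}
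2K_{\gamma_r}-\tr\gamma''+\tfrac34|\gamma'|^2-\tfrac14(\tr\gamma')^2,
\end{equation}
where $K$ denotes Gauss curvature. For the smoothed metric, the tangential derivatives and the first derivative in $r$ are uniformly bounded. The second derivative in $r$ equals $\phi_\e(r)(\gamma'_{0+}-\gamma'_{0-})+O(1)$. On the support of $\phi_\e$ the smoothed metric is $\gamma_0+O(\e)$, and $\tr_{\gamma_0}(\gamma'_{0+}-\gamma'_{0-})=-4j$. This gives the bound on $b_\e$. Away from $S$ the convergence is smooth.
\end{proof}

We use Perelman's theorem in the following form. See \cite[\S8]{Pe}, \cite[\S93]{KL} and \cite{An}. The total volume of the hyperbolic pieces of $N$ equals $v_3\|N\|$ by \cite{Th,So}.

\begin{theorem}[Perelman]\label{thm:P}
If $g$ is a smooth metric with $R_g\geq-6$ on a closed three-manifold $N$, then $\Vol(N,g)\geq v_3\|N\|$.
\end{theorem}

\begin{proposition}\label{prop:closed}
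Every metric with corners on a closed three-manifold $N$ satisfies $\V(N,g)\geq v_3\|N\|$. In particular, every smooth metric satisfies
\begin{equation}\label{eq:closed}
\int_N\Big(\frac{R_g^-}6\Big)^{\frac32}d\mu_g\geq v_3\|N\| .
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\|N\|>0$. Then $N$ has no metric with $R\geq0$, since its small multiples would violate Theorem \ref{thm:P}. So every smooth conformal class contains a metric with $R=-6$. By Lemma \ref{lem:VF}, $\V$ is the volume of this metric. This proves both assertions for smooth $g$.

Now let $g$ have corners, and let $J^\e$ be the functional of $g_\e$. By Lemma \ref{lem:smooth}, $b_\e\to R_g$ in $L^{3/2}$. Moreover, for $|r|\leq\e$,
$$\int_S|u^2(\cdot,r)-u^2(\cdot,0)|\,d\sigma\leq C\|u\|_{L^2(\{|r|\leq\e\})}\|\nabla u\|_{L^2}=o(1)\|u\|_{H^1}^2 .$$
Together with the Sobolev inequality, these estimates give
$$J^\e[u]\geq J[u]-o(1)\big(\|u\|_{H^1}^2+\|u\|_{L^6}^6\big)$$
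uniformly in $u$. The trace inequality $\int_Su^2\leq\lambda\|\nabla u\|_{L^2}^2+C_\lambda\|u\|_{L^2}^2$ with small $\lambda$ shows that $J[u]\geq c(\|u\|_{H^1}^2+\|u\|_{L^6}^6)-C$ for some $c>0$. Hence $J^\e\geq(1-o(1))J-o(1)$. Therefore $\V(N,g)\geq\limsup_{\e\to0}\V(N,g_\e)\geq v_3\|N\|$.
\end{proof}

\section{Proof of Theorem \ref{thm:concave}}\label{S3}

The following identity computes the cost of a Fuchsian collar.

\begin{lemma}\label{lem:1D}
For $t>0$ and $\varphi\in H^1(0,t)$,
$$\int_0^t(8\varphi'^2-6\varphi^2+2\varphi^6)\cosh^2r\,dr+\sinh t\cosh t\,\big(4\varphi(t)^2-2\varphi(t)^4\big)\geq-2t .$$
\end{lemma}

\begin{proof}
Write $c=\cosh r$, $s=\sinh r$ and $\psi=\varphi^2-1$. We have
$$-6\varphi^2+2\varphi^6=-4+2\psi^2(\varphi^2+2),\qquad4\varphi^2-2\varphi^4=2-2\psi^2,$$
and $4\int_0^tc^2\,dr=2t+2\sinh t\cosh t$. Since $s(0)=0$, the left side of the asserted inequality equals
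$$-2t+\int_0^t\Big(8c^2\varphi'^2+2c^2\psi^2(\varphi^2+2)-2(sc\,\psi^2)'\Big)dr .$$
Now $(sc\,\psi^2)'=(c^2+s^2)\psi^2+4sc\,\psi\varphi\varphi'$ and $c^2-s^2=1$. So the integrand is
\[2(2c\varphi'-s\psi\varphi)^2+2\psi^2(1+\varphi^2)\geq0 .\qedhere\]
\end{proof}

\begin{proposition}\label{prop:V}
For every conformal class on $M$ and every $t>0$,
$$\V_{\tanh t}(M,[g])\geq V(M)-\pi\chi_-(\pa M)\,t .$$
\end{proposition}

\begin{proof}
Put $\theta=\tanh t$ and $\Sigma=\pa M$, and fix $\e>0$. By uniformization, the conformal class induced on $\Sigma$ contains a metric $\gamma$ with
$$K_\gamma\geq-1,\qquad\Area(\Sigma,\gamma)\leq2\pi\chi_-(\Sigma)+\e .$$
Indeed, take the hyperbolic metric on each component of negative Euler characteristic, and a small flat or round metric on the others. Choose the representative $g$ of the class so that it induces $\cosh^2t\,\gamma$ on $\Sigma$.

Let $P=\Sigma\times[-t,t]$ with the metric $dr^2+\cosh^2r\,\gamma$. It has
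$$R=-6+\frac{2(K_\gamma+1)}{\cosh^2r}\geq-6,\qquad h=\theta .$$
We discard the tangential gradient and apply Lemma \ref{lem:1D} to both halves of each segment $\{x\}\times[-t,t]$. This gives
$$J^P_{-\theta}[u]\geq-4t\Area(\Sigma,\gamma)\qquad\text{for all }u\in H^1(P),$$
where the superscript indicates the manifold.

Attach copies $M_\pm$ of $(M,g)$ to the two ends of $P$. The result is a metric with corners on $DM$. The terms $\pm2\theta\int u^4\,d\sigma$ cancel along the corners, so for $u\in H^1(DM)$,
$$J[u]=J^{M_-}_\theta[u]+J^P_{-\theta}[u]+J^{M_+}_\theta[u]\geq-8\V_\theta(M,[g])-4t\Area(\Sigma,\gamma).$$
By Proposition \ref{prop:closed}, we obtain $2V(M)\leq2\V_\theta(M,[g])+t(2\pi\chi_-(\Sigma)+\e)$. Let $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:concave}]
Inequality \eqref{eq:main} follows from Lemma \ref{lem:VF} and Proposition \ref{prop:V}.

Suppose that $V(M)>0$ and that equality holds, and put $\theta=\tanh t$. Then $F_\theta(g)>0$. Otherwise the left side of \eqref{eq:main} would vanish for every $t$, which is impossible for small $t$. Thus $\V_\theta=F_\theta(g)>0$, and by Lemma \ref{lem:VF} we may rescale so that $R_g=-6$ and $h_g=-\theta$.

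By \eqref{eq:main}, $g$ minimizes $F_\theta$ among all metrics. The function $(h^-)^2/(2\theta)$ agrees with $-h-\theta/2$ to first order at $h=-\theta$. Lemma \ref{lem:var} therefore gives
$$\int_M\langle\Ric_g+2g,k\rangle\,d\mu_g+\int_{\pa M}\langle A_g+\theta g|_{\pa M},k|_{\pa M}\rangle\,d\sigma_g=0$$
for every symmetric two-tensor $k$. Hence $\Ric_g=-2g$, so $g$ is hyperbolic, and $A_g=-\theta g|_{\pa M}$.

Conversely, let $g$ be such a metric. By the Gauss equation, the boundary metric is $\cosh^2t\,\gamma$ with $K_\gamma=-1$. Attach $(\pa M\times[0,t],dr^2+\cosh^2r\,\gamma)$ along $r=t$. The result is a hyperbolic manifold with totally geodesic boundary, whose volume is $V(M)$. Hence
$$V(M)=\Vol(M,g)+\pi\chi_-(\pa M)(t+\sinh t\cosh t).$$
Since $\frac\theta2\Area(\pa M,g)=\pi\chi_-(\pa M)\sinh t\cosh t$, this is equality in \eqref{eq:main}.
\end{proof}

\section{Compactly supported deformations}\label{S4}

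In Sections \ref{S4}--\ref{S6}, $(M,g_0)$ is a compact hyperbolic three-manifold with strictly convex boundary. Its holonomy group $\Gamma$ is convex cocompact, and $M$ embeds isometrically in $X=\mathbb H^3/\Gamma$ (see \cite[I.1.4 and I.2.4]{CEG}). Outside $M$ we have $g_0=dr^2+\gamma_r$ on $\pa M\times[0,\infty)$. The principal curvatures of $\pa M_r$ are
\begin{equation}\label{eq:kappa}
\kappa_i(r)=\frac{\kappa_i(0)+\tanh r}{1+\kappa_i(0)\tanh r},\qquad i=1,2 .
\end{equation}
They are positive and equal to $1+O(e^{-2r})$. In particular $\Area(\pa M_r)\leq Ce^{2r}$.

We need two results from hyperbolic geometry.
\begin{enumerate}
\item[(a)] (Brooks \cite{Br}) A non-elementary convex cocompact Kleinian group has arbitrarily small quasiconformal deformations which are contained in cocompact discrete groups of isometries of $\mathbb H^3$.
\item[(b)] (Agol \cite[\S9]{Ag}, with Scott's criterion \cite[Lemma 1.4]{Sco}) Let $Z\to N_0$ be a covering of a closed hyperbolic three-manifold with $\pi_1(Z)$ finitely generated, and let $K\subset Z$ be compact. Then the covering factors through a finite cover of $N_0$ in which $K$ embeds.
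\end{enumerate}

\begin{lemma}\label{lem:close}
There are hyperbolic metrics $g_i\to g_0$ in $C^\infty(M)$ such that each $(M,g_i)$ has a finite cover, possibly disconnected, which embeds isometrically in a closed oriented hyperbolic manifold.
\end{lemma}

\begin{proof}
If $\Gamma$ is elementary, take its Klein combination with a Schottky group of rank two whose circles are sufficiently small. This embeds $M$ isometrically in a larger manifold of the same kind with non-elementary group. So we may assume that $\Gamma$ is non-elementary.

By (a), there are faithful representations $\varrho_i$ of $\Gamma$ which converge to the inclusion and whose images lie in cocompact discrete groups $\Lambda_i$. By the Ehresmann--Thurston principle \cite[I.1.7]{CEG}, for large $i$ the representation $\varrho_i$ is the holonomy of a hyperbolic metric $g_i$ on $M$, and $g_i\to g_0$ smoothly. The boundary remains strictly convex, so $(M,g_i)$ embeds in $\mathbb H^3/\varrho_i(\Gamma)$.

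By Selberg's lemma, $\Lambda_i$ has a torsion-free, orientation-preserving subgroup $\Lambda_i'$ of finite index. The manifold $Z=\mathbb H^3/(\varrho_i(\Gamma)\cap\Lambda_i')$ is a finite cover of $\mathbb H^3/\varrho_i(\Gamma)$, and it covers $N_0=\mathbb H^3/\Lambda_i'$. Apply (b) to the preimage of $M$ in $Z$.
\end{proof}

\begin{proposition}\label{prop:compact}
Let $g$ be a metric on $X$ which is smooth or has corners with nonnegative jump. If $g=g_0$ outside $M_\rho$, then
$$\int_{M_\rho}\Big(\frac{R_g^-}6\Big)^{\frac32}d\mu_g\geq\Vol(M_\rho,g_0).$$
\end{proposition}

\begin{proof}
Increasing $\rho$ adds the same amount to both sides. So we may assume that $g=g_0$ near $\pa M_\rho$. Since $j\geq0$, the functions $R_{g_\e}^-$ of Lemma \ref{lem:smooth} are uniformly bounded. By dominated convergence, we may also assume that $g$ is smooth.

Apply Lemma \ref{lem:close} to $M_\rho$, whose boundary is strictly convex by \eqref{eq:kappa}. We obtain metrics $g_i$ and covers of $(M_\rho,g_i)$, of degrees $d_i$, embedded in closed hyperbolic manifolds $N_i$. For large $i$, the tensor $\tilde g_i=g+g_i-g_0$ is a metric on $M_\rho$, and it equals $g_i$ near the boundary. Give $N_i$ the lift of $\tilde g_i$ on the embedded cover, and the hyperbolic metric elsewhere.

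The hyperbolic volume of $N_i$ is $v_3\|N_i\|$. Thus the complement of the cover contributes equally to both sides of \eqref{eq:closed}, and
$$d_i\int_{M_\rho}\Big(\frac{R_{\tilde g_i}^-}6\Big)^{\frac32}d\mu_{\tilde g_i}\geq d_i\Vol(M_\rho,g_i).$$
Divide by $d_i$ and let $i\to\infty$.
\end{proof}

For the equality cases we need a standard form of quasiconformal rigidity. We recall its proof.

\begin{lemma}\label{lem:rigid}
Let $g$ be a hyperbolic metric on $X$ with $|g-g_0|_{g_0}\to0$ at infinity. Then there is an isometry $(X,g_0)\to(X,g)$. If $g=g_0$ outside $M$, it can be chosen to be the identity outside $M$.
\end{lemma}

\begin{proof}
The identity $(X,g_0)\to(X,g)$ lifts to an equivariant bi-Lipschitz map $\Phi$ of $\mathbb H^3$. It extends to a quasiconformal map $\varphi$ of the sphere at infinity.

Let $\xi$ be a point in the domain of discontinuity of $\Gamma$ at which $\varphi$ has a nonsingular differential. Use upper half-space models in which $\xi=\varphi(\xi)=0$ and $\varphi(\infty)=\infty$. The maps $\Phi_\lambda(x)=\lambda^{-1}\Phi(\lambda x)$ are uniformly bi-Lipschitz, and their boundary maps converge to $d\varphi(0)$ as $\lambda\to0$. By the stability of quasi-geodesics, a subsequence converges locally uniformly to a bi-Lipschitz map with boundary values $d\varphi(0)$. The projections to $X$ of the points $(0,0,\lambda)$ leave every compact set, so the limit is an isometry. Hence $d\varphi(0)$ is conformal.

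The limit set of $\Gamma$ has measure zero \cite{Ah}. So $\varphi$ is conformal almost everywhere, and is therefore a M\"obius transformation. Its extension to $\mathbb H^3$ is equivariant and descends to the required isometry.

Suppose that $g=g_0$ outside $M$. On each component of the preimage of $X\setminus M$, the map $\Phi$ is then the restriction of an isometry of $\mathbb H^3$. This isometry agrees with $\varphi$ on an open subset of the sphere, so it is the extension of $\varphi$.
\end{proof}

\section{A parabolic extension and proof of Theorem \ref{thm:convex}}\label{S5}

On $\pa M\times[0,\infty)$ put $h_0=\frac12(\kappa_1+\kappa_2)$ and $\kappa=\kappa_1\kappa_2>0$. The Gauss curvature of $\gamma_r$ is $\kappa-1$. For a positive function $u$, the level sets of $r$ have mean curvature $h_0/u$ in the metric $u^2dr^2+\gamma_r$. The scalar curvature of this metric is given by (compare \cite{ST1})
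\begin{equation}\label{eq:Ru}
R+6=\frac2{u^3}\Big(2h_0\,\pa_ru-u^2\Delta_{\gamma_r}u-(\kappa+2)(u-u^3)\Big).
\end{equation}
For $g$ as in Theorem \ref{thm:convex}, we are thus led to the problem
\begin{equation}\label{eq:flow}
2h_0\,\pa_ru=u^2\Delta_{\gamma_r}u+(\kappa+2)(u-u^3),\qquad u(\cdot,0)=\frac{h_{g_0}}{h_g}.
\end{equation}

\begin{lemma}\label{lem:flow}
Problem \eqref{eq:flow} has a smooth positive solution for all $r\geq0$, and $|u-1|\leq Ce^{-5r/2}$.
\end{lemma}

\begin{proof}
Let $\beta(r)=\min_{\pa M}(\kappa+2)/(2h_0)$. By \eqref{eq:kappa}, $\beta$ is positive and tends to $\frac32$. The functions
$$u_\pm(r)=\Big(1+c_\pm\exp\Big(-2\int_0^r\beta\Big)\Big)^{-\frac12},\qquad-1<c_+<0<c_-,$$
solve $u'=\beta(u-u^3)$ and satisfy $u_-<1<u_+$. So $u_+$ is a supersolution and $u_-$ is a subsolution of the equation in \eqref{eq:flow}. Choose $c_\pm$ so that $u_-(0)<u(\cdot,0)<u_+(0)$.

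A solution exists for a short time, and the maximum principle gives $u_-\leq u\leq u_+$ as long as it exists. The equation is therefore uniformly parabolic on bounded intervals. By the Krylov--Safonov and Schauder estimates, the solution exists for all $r$. The decay follows from the formula for $u_\pm$.
\end{proof}

Let $\hat g$ be equal to $g$ on $M$ and to $u^2dr^2+\gamma_r$ outside $M$. It has a corner with zero jump along $\pa M$, and $R_{\hat g}\geq-6$. Define
$$D(r)=\Vol(M_r,\hat g)-\Vol(M_r,g_0)-\int_{\pa M_r}\Big(\frac{h_0}u-h_0\Big)d\sigma .$$
Then $D(0)$ is the left side of \eqref{eq:ST} minus the right side.

\begin{lemma}\label{lem:mono}
We have $\displaystyle D'(r)=-\frac12\int_{\pa M_r}\kappa\,\frac{(u-1)^2}u\,d\sigma$ and $\displaystyle\lim_{r\to\infty}D(r)\geq0$.
\end{lemma}

\begin{proof}
Since $\pa_r\kappa_i=1-\kappa_i^2$ and $\pa_r\,d\sigma=2h_0\,d\sigma$, we have $\pa_r(h_0\,d\sigma)=(1+\kappa)\,d\sigma$. Using \eqref{eq:flow} and $\int\Delta_{\gamma_r}u\,d\sigma=0$, we find
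\begin{align*}
\frac d{dr}\int_{\pa M_r}\frac{h_0}u\,d\sigma&=\int_{\pa M_r}\Big(\frac{1+\kappa}u-\frac{\kappa+2}2\Big(\frac1u-u\Big)\Big)d\sigma\\
&=\int_{\pa M_r}\Big(u+\frac\kappa2\Big(u+\frac1u\Big)\Big)d\sigma .
\end{align*}
Also $\frac d{dr}\Vol(M_r,\hat g)=\int_{\pa M_r}u\,d\sigma$. Subtracting the same identities for $u=1$ gives the formula for $D'$. In particular the limit exists in $[-\infty,\infty)$.

For large $T$, let $\e_T=\max|u(\cdot,T)-1|$. Fix a cut-off function $\eta$ on $[0,1]$ which equals $1$ near $0$ and vanishes near $1$. Consider the metric which equals $\hat g$ on $M_T$, equals
$$\big(1+\e_T\eta(r-T)\big)^2dr^2+\gamma_r\qquad\text{for }T\leq r\leq T+1,$$
and equals $g_0$ outside $M_{T+1}$. Its jump along $\pa M_T$ is $h_0\big(u^{-1}-(1+\e_T)^{-1}\big)\geq0$. By \eqref{eq:Ru}, it has $R=-6+O(\e_T)$ on $M_{T+1}\setminus M_T$, a region of volume $O(e^{2T})$. Since $R_{\hat g}^-\leq6$, Proposition \ref{prop:compact} gives
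$$\Vol(M_T,\hat g)\geq\Vol(M_T,g_0)-C\e_Te^{2T}.$$
The boundary integral in $D(T)$ is also $O(\e_Te^{2T})$. By Lemma \ref{lem:flow}, we conclude that $D(T)\geq-Ce^{-T/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Lemma \ref{lem:mono} gives $D(0)\geq0$, which is \eqref{eq:ST}.

Suppose that $D(0)=0$. Then $D'\equiv0$, so $u\equiv1$. Hence $h_g=h_{g_0}$, $\Vol(M,g)=\Vol(M,g_0)$, and $\hat g=g_0$ outside $M$. Proposition \ref{prop:compact} now forces $R_g=-6$. It also shows that $\hat g$ minimizes
$$I=\int_{M_1}(R^-/6)^{3/2}\,d\mu$$
among metrics with zero jump which equal $g_0$ outside $M_1$. Applying Lemma \ref{lem:var} to variations supported in the interior of $M$, we see that $g$ is hyperbolic.

We claim that the trace-free tensor $B=A_g-A_{g_0}$ on $\pa M$ vanishes. After changing $g$ by a diffeomorphism which fixes $\pa M$, we may write $\hat g=dr^2+\hat\gamma_r$ on both sides of $\pa M$. Let $B_r$ be the trace-free part of $B$ with respect to $\hat\gamma_r$. Let $\eta(r)$ be a cut-off function with small support which equals $1$ near $0$, and put
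$$\hat g(s)=dr^2+\hat\gamma_r\exp\big(s\,\eta(r)\,\hat\gamma_r^{-1}B_r\big).$$
The area forms of the level sets of $r$ do not depend on $s$. Hence neither do their mean curvatures, and $\hat g(s)$ has zero jump. The terms $\int h\,d\sigma$ in Lemma \ref{lem:var} are thus constant. Applying that lemma to $M$ and to $\overline{M_1\setminus M}$, we obtain
$$0=\frac d{ds}\Big|_{s=0}I(\hat g(s))=\frac14\int_{\pa M}\langle A_g-A_{g_0},B\rangle\,d\sigma=\frac14\int_{\pa M}|B|^2\,d\sigma .$$
This proves the claim.

In Gaussian coordinates, a hyperbolic metric is determined by the first and second fundamental forms of the initial surface. Hence $\hat g$ is a smooth hyperbolic metric on $X$, and Lemma \ref{lem:rigid} supplies the required diffeomorphism. The converse is clear.
\end{proof}

\section{Proof of Theorem \ref{thm:mass}}\label{S6}

We begin with an estimate which requires no lower bound on the curvature.

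\begin{lemma}\label{lem:G}
Let $g$ satisfy \eqref{eq:decay}. Then, uniformly for $\rho'\geq\rho$,
\begin{equation}\label{eq:mdiff}
m_{\rho'}(g)-m_\rho(g)=\int_{M_{\rho'}\setminus M_\rho}(R_g+6)\,d\mu_g+O(e^{(2-2\delta)\rho}).
\end{equation}
Moreover, the quantity
$$G_\rho(g)=\frac14m_\rho(g)+\int_{M_\rho}\Big[\Big(\frac{R_g^-}6\Big)^{\frac32}-1\Big]d\mu_g$$
satisfies $\liminf_{\rho\to\infty}G_\rho(g)\geq0$.
\end{lemma}

\begin{proof}
Since $\Ric_{g_0}=-2g_0$, we have
\begin{align*}
R_g+6&=\dv(\dv k-d\tr k)+2\tr k+O(e^{-2\delta r}),\\
d\mu_g&=\big(1+\tfrac12\tr k+O(e^{-2\delta r})\big)d\mu_{g_0}.
\end{align*}
The divergence theorem and the bound $\Area(\pa M_r)\leq Ce^{2r}$ give \eqref{eq:mdiff}. The error depends on $g$ only through the constants in \eqref{eq:decay}.

Let $\eta$ be a cut-off function equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac34,\infty)$. Put $g_\rho=g_0+\eta(r-\rho)k$ and $U=M_{\rho+1}\setminus M_\rho$. By \eqref{eq:kappa}, the metrics $g_\rho$ satisfy \eqref{eq:decay} uniformly in $\rho$. Applying \eqref{eq:mdiff} to $g_\rho$, we get
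$$\Vol(M_{\rho+1},g_\rho)-\Vol(M_{\rho+1},g_0)=\frac14m_\rho(g)+\frac14\int_U(R_{g_\rho}+6)\,d\mu_{g_\rho}+o(1).$$
On $U$ we have
$$\Big(\frac{R_{g_\rho}^-}6\Big)^{\frac32}-1=-\frac14(R_{g_\rho}+6)+O(e^{-2\delta\rho}).$$
When we add the integral of this identity to the previous one, the linear terms cancel. Hence
$$\int_{M_{\rho+1}}\Big(\frac{R_{g_\rho}^-}6\Big)^{\frac32}d\mu_{g_\rho}-\Vol(M_{\rho+1},g_0)=G_\rho(g)+o(1).$$
The left side is nonnegative by Proposition \ref{prop:compact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
Since $R_g\geq-6$, formula \eqref{eq:mdiff} shows that $m(g)$ exists in $(-\infty,\infty]$. Lemma \ref{lem:G} gives
$$m(g)\geq4\int_X\Big[1-\Big(\frac{R_g^-}6\Big)^{\frac32}\Big]d\mu_g\geq0 .$$
If $m(g)=0$, then $R_g=-6$ and $G_\rho(g)\to0$. Let $g'$ be any metric which agrees with $g$ outside a compact set $K$. For large $\rho$,
$$G_\rho(g')-G_\rho(g)=\int_K\Big(\frac{R_{g'}^-}6\Big)^{\frac32}d\mu_{g'}-\int_K\Big(\frac{R_g^-}6\Big)^{\frac32}d\mu_g .$$
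This difference is nonnegative, by Lemma \ref{lem:G} applied to $g'$. Lemma \ref{lem:var} now gives $\Ric_g=-2g$, and Lemma \ref{lem:rigid} completes the proof.
\end{proof}

\section{Applications of the inequalities}\label{S7}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
Suppose that some conformal class has $Y_{a,b}\geq-\lambda$, where $\lambda\geq0$. Put $x=\|u\|_{L^6(M)}^2$ and $y=\|u\|_{L^4(\pa M)}^2$. For every $\vartheta>0$, \eqref{eq:young} gives
$$J_\vartheta[u]\geq(2x^3-\lambda ax)+(2\vartheta y^2-4\lambda by)\geq-4\Big(\frac{\lambda a}6\Big)^{\frac32}-\frac{2\lambda^2b^2}\vartheta .$$
By Proposition \ref{prop:V}, it follows that
\begin{equation}\label{eq:lambda}
\Big(\frac{\lambda a}6\Big)^{\frac32}+\frac{\lambda^2b^2}{2\tanh t}\geq V(M)-\pi\chi_-(\pa M)\,t\qquad\text{for all }t>0 .
\end{equation}

(i) If $V(M)>0$, the right side of \eqref{eq:lambda} is positive for small $t$. So $\lambda$ has a positive lower bound which is independent of the conformal class. Taking $a=0$ and $b=\frac14$ gives the estimate for $\sigma_Q$.

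(ii) In the metric $g_*$, H\"older's inequality gives
$$E[u]\geq-6\int_Mu^2\,d\mu-4\theta\int_{\pa M}u^2\,d\sigma\geq-ax-4by,$$
with equality for $u=1$. Thus $Y_{a,b}(M,[g_*])=-1$.

Write $v=\Vol(M,g_*)$ and $\alpha=\Area(\pa M,g_*)$. If $\theta<1$, choose $t$ with $\tanh t=\theta$. By the computation at the end of Section \ref{S3}, the right side of \eqref{eq:lambda} is $v+\frac12\theta\alpha$. If $\theta=1$, the boundary consists of flat tori. Attaching cusps shows that $V(M)=v+\frac12\alpha$, and we let $t\to\infty$. In both cases \eqref{eq:lambda} becomes
$$\lambda^{\frac32}v+\tfrac12\lambda^2\theta\alpha\geq v+\tfrac12\theta\alpha .$$
Hence $\lambda\geq1$, so no conformal class has $Y_{a,b}>-1$.

(iii) Let $\e>0$ be small. Give each tetrahedron the metric of a regular Euclidean tetrahedron with edge length $2+2\e^2$, and remove the unit balls about its vertices. The solid angle at each vertex is $\omega$. We obtain a flat metric on $M$, with cone singularities along the edges, whose boundary has area $4\omega\ell$ and mean curvature $-1$.

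Near an edge the metric is $ds^2+c^2s^2d\phi^2+dz^2$ for some $c>0$, and $M$ is the region
$$|z|\leq1+\e^2-\sqrt{1-s^2}.$$
Fix a smooth function $f$, positive on $(0,1]$, with $f(s)=s$ near $0$ and $f(s)=cs$ near $1$. On $\{s\leq\e\}$, replace $cs$ by $\e f(s/\e)$. Doing this at every edge gives a smooth metric on $M$.

Let $U$ be the union of the modified regions. Then $|R|\leq C\e^{-2}$ in $U$ and $|h|\leq C$ on $U\cap\pa M$, and $U\cap\pa M$ has area $O(\e^2)$. The vertical segments in $U$ have length $O(\e^2)$ and end on $\pa M$. Integrating along them, we get
$$\int_Uu^2\,d\mu\leq C\e^2\int_{U\cap\pa M}u^2\,d\sigma+C\e^4\int_U|\nabla u|^2\,d\mu .$$
For small $\e$, it follows that
$$E[u]\geq-4\int_{\pa M\setminus U}u^2\,d\sigma-C\int_{U\cap\pa M}u^2\,d\sigma\geq-\big(8\sqrt{\omega\ell}+C\e\big)\|u\|_{L^4(\pa M)}^2 .$$
Letting $\e\to0$ proves (iii).
\end{proof}

The exterior of the figure-eight knot has $\ell=2$, $V=2v_3$ and $\chi_-=0$. Thus $-8\sqrt{2\omega}\leq\sigma_Q\leq-8\sqrt{v_3}$, which gives the numerical bounds stated in the introduction.

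Theorem \ref{thm:concave} has content even for flat metrics. It bounds the Willmore energy of a knotted torus from below in terms of the volume of the knot complement.

\begin{corollary}
Let $T\subset\mathbb R^3$ be a smooth embedded torus which bounds, in $S^3=\mathbb R^3\cup\{\infty\}$, a solid torus whose core is a hyperbolic knot $K$. Then
$$\int_Th^2\,d\sigma\geq4\pi+2\Vol(S^3\setminus K).$$
\end{corollary}

\begin{proof}
The integral is M\"obius invariant, so we may assume that $\infty$ lies inside the solid torus. The knot exterior $M$ is then a compact domain in $\mathbb R^3$. Apply \eqref{eq:main} to the Euclidean metric and let $t\to\infty$. This gives $\int_T(h^-)^2\,d\sigma\geq2V(M)$. On the set where $T$ touches the boundary of its convex hull, both principal curvatures are nonnegative and the Gauss map is onto. So this set contributes at least a further $4\pi$.
\end{proof}

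\end{document}
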